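\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}

\title[Perfect circle-valued Morse functions]{Perfect circle-valued Morse functions on hyperbolic manifolds of dimension $8$, $10$ and $12$}
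\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each of the dimensions $8$, $10$ and $12$ some cusped hyperbolic manifold has a perfect circle-valued Morse function. Examples were previously known up to dimension $7$. Along the way, we show that the lattices of rational quadratic forms satisfy the Singer conjecture in every characteristic, in even dimension at most $12$.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Agol and Wise \cite{Ago13,Wis21}, finite-volume hyperbolic $3$-manifolds virtually fibre over the circle. In even dimension the Euler characteristic rules out fibrations, and one asks instead for a circle-valued Morse function with as few critical points as the Euler characteristic allows. Such a function is called \emph{perfect}.

Beyond dimension $3$, examples have been found one dimension at a time: by Battista and Martelli in dimension $4$ \cite{BM22}, by Italiano, Martelli and Migliorini in dimension $5$ \cite{IMM23}, by Italiano and Migliorini in dimension $6$ \cite{IM25}, and very recently by Guo in dimension $7$ \cite{Guo26}. All these constructions use finite-volume right-angled polytopes, of which none is known above dimension $8$.

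In this paper we treat the next three even dimensions. Let $\Gamma_n$ be the group of isometries of $\HH^n$ given by the integral automorphisms of the form $I_{n,1}=-x_0^2+x_1^2+\dots+x_n^2$.

\begin{maintheorem}\label{thm:main}
Let $n\in\{8,10,12\}$. The orbifold $\HH^n/\Gamma_n$ is finitely covered by a hyperbolic manifold $M^n$ that admits a perfect circle-valued Morse function. All its critical points have index $n/2$.
\end{maintheorem}

For $n=8$ this answers, up to a finite cover, the question raised in \cite[Section 8]{IM25} about the $8$-manifold of \cite{IMM24}. As in \cite{BM22,IM25}, the theorem has the following consequence.

\begin{maincorollary}\label{cor:main}
Let $n=2k\in\{8,10,12\}$. There are infinitely many finite-volume hyperbolic $n$-manifolds with handle decompositions in which the number of handles of index different from $k$ is uniformly bounded. Moreover, $\pi_1(M^n)$ maps onto $\Z$ with kernel of type $\mathcal F_{k-1}$ but not $\mathcal F_k$.
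\end{maincorollary}

\subsection*{Perfect Morse functions}
We identify a cusped manifold $M$ with the compact manifold obtained by truncating its cusps. A circle-valued Morse function on $M$ is required to restrict to a fibration on $\partial M$. It is \emph{perfect} if the number of its critical points is $|\chi(M)|$, which is automatic when they all have the same index.

\subsection*{The Singer conjecture in positive characteristic}
If all critical points have middle index, then the $\ell^2$-Betti numbers $b_i^{(2)}(\,\cdot\,;\F)$ vanish outside the middle degree over every field $\F$. For hyperbolic manifolds this vanishing is classical over $\Q$, by analysis. Over $\F_p$ it fails for some closed aspherical manifolds with Gromov-hyperbolic fundamental group \cite{AOS24}. Our first step is the following.

\begin{maintheorem}\label{thm:singer}
Let $q$ be a rational quadratic form of signature $(n,1)$, with $n\le 12$ even, and let $G$ be a tame lattice of $q$. Then $b_i^{(2)}(G;\F)=0$ for every field $\F$ and every $i\ne n/2$.
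\end{maintheorem}

Tameness, defined in Section \ref{sec:prelim}, always holds in a finite-index subgroup.

\subsection*{Main techniques}
We do not construct the function explicitly. Like Guo, we look for a character with finitely presented kernel and control its Novikov homology. Guo does this by exact computations with an explicit character, while we use generic characters on unspecified finite covers.

Theorem \ref{thm:singer} is proved by induction on the dimension, in the spirit of Davis and Okun \cite{DO01}. The hard step is from even to odd dimension. We show that part of the middle homology of a geodesic hypersurface dies in the ambient manifold. When the hypersurface covers $\HH^{2k}/\Gamma_{2k}$ with $2k\le10$, the Euler characteristic is so small that this homology is irreducible, and so all of it dies.

Kielak's method \cite{Kie20} turns Theorem \ref{thm:singer} into a statement on Novikov homology over fields. A $p$-adic version of the method gives integer coefficients. Finite presentation of the kernel is not a homological matter, and we import it from the fibration of \cite{IMM23}. Handle theory then produces the function.

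\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects the facts we need on lattices, division rings and characters.
\item Section \ref{sec:singer} proves Theorem \ref{thm:singer}.
\item Section \ref{sec:novikov} deals with Novikov homology over $\Z$.
\item Section \ref{sec:fp} finds characters with finitely presented kernel.
\item Section \ref{sec:handles} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.
\item Section \ref{sec:questions} describes what remains open.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Arithmetic lattices}
Let $e_0,\dots,e_n$ be the standard basis for $I_{n,1}$. We call $x\cdot x$ the \emph{norm} of $x$. Let $s_0$ be the reflection in $e_0-e_1-e_2-e_3$, and for $i\geq1$ let $s_i$ and $r_i$ be the reflections in $e_i-e_{i+1}$ and $e_i$. For $3\le m\le n$ the groups
\[
E_m=\langle s_0,\dots,s_{m-1}\rangle,\qquad \Theta_m=\langle s_0,\dots,s_{m-1},r_m\rangle
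\]
are Coxeter groups on the given generators. We write $B_j$ for a group of signed permutations of $j$ coordinates. Vinberg \cite{Vin72} showed that $\Gamma_n$ is virtually a Coxeter group for $n\le 17$, and in particular that:
\begin{itemize}
\item $\Gamma_2$ is the $(2,4,\infty)$ triangle group, and $\Gamma_n=\Theta_n$ for $3\le n\le 9$;
\item $\Gamma_{10}$ has one more Coxeter generator, the reflection $\rho$ in $3e_0-e_1-\dots-e_{10}$, which commutes with all the others except $r_{10}$, and $\rho r_{10}$ has infinite order;
\item $\Gamma_{12}$ has one more Coxeter generator, the reflection $\rho$ in $3e_0-e_1-\dots-e_{11}$, which commutes with all the others except $s_{11}$, and $\rho s_{11}$ has order $3$.
\end{itemize}

A \emph{lattice} of a rational form $q$ of signature $(n,1)$ is an arithmetic subgroup of $\mathrm O(q,\Q)$ preserving $\HH^n$. We call it \emph{tame} if it lies in a principal congruence subgroup of level $4$, embeds in a right-angled Artin group, and is RFRS in the sense of \cite{Ago08}. For $n\le12$ the form $q$ embeds in $I_{15,1}$, so every lattice of $q$ is virtually tame by \cite{HW10,Ago08}. Tame lattices are bi-orderable, and they preserve the orientation.

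\subsection{Division rings}
Fix a field $\F$, and let $G$ be a subgroup of a right-angled Artin group. A bi-order on $G$ defines the Malcev--Neumann division ring $\F((G))$ of series with well-ordered support. Let $D_G$ be the division subring generated by $\F G$. We use the following facts, for which we refer to \cite{Hug70,JZ21,OS24}.
\begin{enumerate}
\item[(D1)] For $H\le G$ we have $D_H\subseteq D_G$, and elements in distinct cosets of $H$ are linearly independent over $D_H$. This characterises $D_G$ among the division rings generated by $\F G$. So $D_G$ does not depend on the order, and automorphisms of $G$ extend to it.
\item[(D2)] If $G/K$ is amenable, the crossed product $D_K*G/K$ is an Ore domain with ring of fractions $D_G$.
\item[(D3)] The rank over $D_G$ of a matrix over $\F G$ is at least its rank over any division ring to which $\F G$ maps.
\end{enumerate}
We put $h_i(G)=H_i(G;D_G)$, and $b_i^{(2)}(G;\F)$ is its dimension. For $\F=\Q$ these are the usual $\ell^2$-Betti numbers; those of a lattice in $\HH^n$ vanish for $i\neq n/2$ \cite{Luc02}. Infinite amenable groups have $h_*=0$. An inclusion $H\le G$ gives a map $h_i(H)\to h_i(G)$, which is bijective if the index is finite.

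\subsection{Characters}
A \emph{character} of a finitely presented group $G$ is a homomorphism $\varphi\colon G\to\R$, and it is \emph{rational} if it has values in $\Q$. Its \emph{Novikov ring} consists of the series on $G$ with finitely many terms below each level of $\varphi$.

Let $h$ be a $\varphi$-equivariant height function on a Cayley complex. A non-zero $\varphi$ lies in $\Sigma^1$ if there is $\lambda$ such that, for every $a$, any two points of $\{h\ge a+\lambda\}$ are joined in $\{h\ge a\}$. It lies in $\Sigma^2$ if in addition the loops in the first set contract in the second. These conditions are open, and unaffected by passing to a finite-index subgroup. If $\varphi$ is rational, then $\pm\varphi\in\Sigma^2$ if and only if $\ker\varphi$ is finitely presented \cite{BR88,Ren88}.

We also use Sikorav's criterion \cite[Section 5]{Fis24}. If the Novikov homology of $\varphi$ over $\Q$ vanishes in degrees at most $1$, then $\varphi\in\Sigma^1$. If $\varphi$ is rational and this homology vanishes for $\pm\varphi$ in degrees at most $m$, then $\ker\varphi$ is of type $\mathrm{FP}_m(\Q)$.

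To \emph{perturb} a character means to pass to a finite-index subgroup and move the character by an arbitrarily small amount, finitely many times. We keep calling the group $G$.

\section{$\ell^2$-Betti numbers in every characteristic}\label{sec:singer}

In this section $\F$ is any field.

\subsection{The homology of a hypersurface}
Let $G$ be a tame lattice of $I_{2k,1}\oplus\langle d\rangle$, where $k\ge1$ and $d>0$. Let $C\le G$ be the stabiliser of the hyperplane given by $I_{2k,1}$. The map $h_k(C)\to h_k(G)$ does not change when we replace $G$ with a finite-index subgroup.

\begin{lemma}\label{lem:noninj}
If $h_k(C)\neq0$, the map $h_k(C)\to h_k(G)$ is not injective.
\end{lemma}

\begin{proof}
Since $C$ is separable \cite{Lon87}, we may assume that $S=\HH^{2k}/C$ is an embedded non-separating hypersurface of $N=\HH^{2k+1}/G$. Then $G$ is an HNN extension with base $A$ and stable letter $t$, with $C$ and $tCt^{-1}$ contained in $A$. Put $D=D_G$ and $\Omega=D\otimes_{D_C}D$. We claim that
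\[
\partial\colon\Omega\to D\otimes_{D_A}D,\qquad x\otimes y\mapsto xt^{-1}\otimes ty-x\otimes y
\]
is injective.

Let $R$ be the corresponding HNN extension of the ring $D_A$ over $D_C$. It is a semifir, so inverting all its full matrices yields a universal division ring of fractions $U$; see \cite{Coh06} and \cite[Sections 3 and 7]{FSP23}. Since $R$ maps to $D$, ranks over $U$ are at least ranks over $D$. By (D3) they agree for matrices over $\F G$. Both division rings are generated by $\F G$, so $U=D$.

There is a derivation $\delta\colon R\to\Omega$ with $\delta(D_A)=0$ and $\delta(t)=t\otimes1$. It gives a homomorphism from $R$ to the square-zero extension $D\oplus\Omega$, which inverts all full matrices. Hence $\delta$ extends to $D$. The map $x\otimes y\mapsto x\delta(y)$ is a left inverse of $\partial$, and the claim follows.

Let $G$ act on $D$ by left multiplication, and let $D'$ be $D$ with the action $x\mapsto xg^{-1}$. The cusps are acyclic with these coefficients, so absolute and relative cohomology agree. Take $\xi\in H^k(N,\partial N;D')$ and $\eta\in H^k(N;D)$. Evaluating $\xi\cup\eta$ on $[S,\partial S]$ gives an element $\beta\in\Omega$. The two copies of $S$ in the manifold $N$ cut along $S$ are homologous relative to $\partial N$. Therefore $\partial\beta=0$, and so $\beta=0$.

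Suppose that $h_k(C)\to h_k(G)$ is injective. Then the classes $\lambda\circ\eta|_S$, where $\lambda\colon D\to D_C$ is left $D_C$-linear, separate the points of $h_k(C)$ and so span $H^k(S;D_C)$. Symmetrically, the classes $\lambda'\circ\xi|_S$ with $\lambda'$ right $D_C$-linear span $H^k(S,\partial S;D'_C)$. The intersection number of two such classes is $(\lambda'\otimes\lambda)\beta=0$. This contradicts Poincar\'e duality on $S$.
\end{proof}

Next we need a form of the Atiyah conjecture over $\F$. Let $\lcm(\Lambda)$ denote the least common multiple of the orders of the finite subgroups of $\Lambda$.

\begin{lemma}\label{lem:atiyah}
Let $\Lambda$ be a finitely generated Coxeter group, and $H$ a finite-index normal subgroup that embeds in a right-angled Artin group. For every finitely generated $D_H*\Lambda/H$-module $Z$, the number $\lcm(\Lambda)\dim_{D_H}Z/[\Lambda:H]$ is an integer.
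\end{lemma}

\begin{proof}
Shrinking $H$ changes neither the ring nor the number. By \cite[Proposition 3.6 and Lemma A.3]{HMV25} we may then assume that $H$ is good and has the factorisation property. Fix a prime $\ell$, and let $\Lambda'$ be the preimage of a Sylow $\ell$-subgroup of $\Lambda/H$. Under these hypotheses Schreve \cite[proof of Theorem 1.1]{Sch14} finds $K\le H$, normal in $\Lambda'$, such that $H/K$ is torsion-free elementary amenable and $\lcm(\Lambda'/K)=\lcm(\Lambda')$.

By (D2), the ring $D_H*\Lambda'/H$ is the classical ring of fractions of $D_K*\Lambda'/K$. By \cite[Lemma 4.1]{KLM88}, its Grothendieck group of finitely generated modules is generated by modules induced from $D_K*F$, with $F\le\Lambda'/K$ finite. The $D_H$-dimension of such a module is a multiple of $[\Lambda':H]/|F|$. So $\ell$ does not divide the denominator of our number.
\end{proof}

\begin{proposition}\label{prop:dies}
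Suppose that $k\le5$ and that $h_i(C)=0$ for $i<k$. Then the map $h_k(C)\to h_k(G)$ is zero.
\end{proposition}

\begin{proof}
By duality $h_k(C)$ has dimension $|\chi(C)|\neq0$. By Lemma \ref{lem:noninj} the kernel $Z$ has dimension $c|\chi(C)|$, with $0<c\le1$. We show that $c$ is an integer.

Let $\Lambda$ be a lattice of $I_{2k,1}$ that is a Coxeter group. We may assume that $\Lambda$ normalises $G$. Then $Z$ is $\Lambda$-invariant, so Lemma \ref{lem:atiyah}, with $H=C\cap\Lambda$, gives
\[
c\,\lcm(\Lambda)\,|\chi(\Lambda)|\in\Z .
\]
The volume formula of Ratcliffe and Tschantz \cite{RT97} reads
\[
|\chi(\Gamma_{2k})|=(2^k\pm1)\prod_{j=1}^k\frac{|\zeta(1-2j)|}{2},
\]
with the plus sign exactly when $k\equiv0,1\pmod 4$. The first five factors of the product are $\frac1{24},\frac1{240},\frac1{504},\frac1{480},\frac1{264}$. For $2\le k\le5$, the Coxeter diagram shows that the order of every finite subgroup of $\Gamma_{2k}$ divides that of $B_{2k}$ or of some $E_j\times B_{2k-j}$ with $j\le8$. We obtain the following values.
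\[
\begin{array}{c|ccccc}
2k&2&4&6&8&10\\\hline
\lcm(\Gamma_{2k})&2^3&2^7\cdot3\cdot5&2^{10}\cdot3^4\cdot5&2^{15}\cdot3^5\cdot5^2\cdot7&2^{18}\cdot3^5\cdot5^2\cdot7\\
\lcm(\Gamma_{2k})\,|\chi(\Gamma_{2k})|&1&1&1&17&1
\end{array}
\]
It remains to exclude the denominator $17$ when $2k=8$. For this we take the simplex group $\Lambda=[3^{4,3,1}]$. Its root lattice is the sum of the $E_7$ lattice and a hyperbolic plane, which is rationally similar to $I_{8,1}$. Its covolume is $\pi^4/4572288000$ \cite{JKRT99}, so $\chi(\Lambda)=1/|E_8|$. Finally $17\nmid\lcm(\Lambda)$, because $\Lambda\le \mathrm{GL}_9(\Z)$.
\end{proof}

\subsection{Admissible forms}
Intersections of hyperplanes carry many different forms, so we need a class that is stable enough for an induction. The \emph{discriminant} of a form of rank $2m$ is $(-1)^m\det$.

\begin{definition}
A form of signature $(2k+1,1)$, with $k\geq1$, is \emph{admissible} if it is a positive multiple of some $I_{2k,1}\oplus\langle d\rangle$ and its discriminant is not a square in $\Q_2$.
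\end{definition}

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item Every rational form of signature $(2k,1)$, with $k\ge2$, has an admissible subform of signature $(2k-1,1)$.
\item Let $I_{2k,1}\oplus\langle d\rangle$ be admissible. Suppose that two vectors of norm $d$ span a positive definite plane that is isotropic over $\Q_2$. Then the orthogonal complement $q'$ of this plane is admissible if $k\ge2$, and anisotropic if $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Witt cancellation and the Hasse--Minkowski theorem \cite{Ser73}. Write $I_m$ for a sum of $m$ squares. For $a>0$ we have $aI_{1,1}\cong I_{1,1}$ and $aI_4\cong I_4$, and also $aI_2\cong I_2$ if $a$ is a sum of two squares.

(1) The form splits as $I_{2k-3,1}\oplus T$, with $T$ ternary. The form $T\oplus(-I_2)$ is indefinite of rank $5$, so $T$ represents some $a>0$ that is a sum of two squares. Our form is therefore the sum of $aI_{2k-2,1}$ and a binary form. The values of the latter meet more than one square class of $\Q_2$, so one of them gives a non-square discriminant.

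(2) Removing a hyperbolic plane over $\Q_2$ does not change the discriminant, so that of $q'$ is not a square in $\Q_2$. This settles the case $k=1$. In general $q'\oplus\langle a\rangle\cong I_{2k,1}$ for some $a>0$. If $k$ is odd, then $I_{2k,1}\cong aI_{2k-1,1}\oplus\langle1\rangle$, so $q'\cong aI_{2k-2,1}\oplus\langle1\rangle$. If $k$ is even, the discriminant is $-a$, so $a$ is a sum of three squares. Hence $q'\cong I_{2k-3,1}\oplus\langle x,y\rangle\cong xI_{2k-2,1}\oplus\langle y\rangle$ for some $x,y>0$.
\end{proof}

\subsection{The induction}
Let $q$ have signature $(n,1)$, with $n\ge3$, and let $d>0$ be a value of $q$. Let $\cK$ be the simplicial complex whose vertices are the rational vectors of norm $d$, and whose simplices are the bases of positive definite subspaces. If $q$ is isotropic, let $\cK'\subset\cK$ consist of the simplices in which any two vertices span a plane that is isotropic over $\Q_2$.

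\begin{lemma}\label{lem:connected}
The complexes $\cK$ and $\cK'$ are $(n-2)$-connected.
\end{lemma}

\begin{proof}
Let $V$ be a finite set of vertices. The hyperplanes $v^\perp$ are dense among all hyperplanes. So we can choose, one vector at a time, a countable set $V'$ of vertices whose hyperplanes are locally finite, cut $\HH^n$ into bounded cells, and are in general position with respect to each other and to the intersections of those of $V$. For instance, we may approximate the facets of a sequence of polytopes that exhausts $\HH^n$.

In the case of $\cK'$ we also want each new vector to span a $\Q_2$-isotropic plane with each earlier one, including those of $V$. Take isotropic vectors $u,u'$ with $u\cdot u'=1$, such that $u$ is orthogonal to no earlier vector. The vectors near $tu+du'/2t$ have the required property when $|t|_2$ is large. By weak approximation on the quadric $q=d$, this is compatible with the real conditions.

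Let $\sigma\subseteq V$ be a simplex with $j\ge0$ vertices. The part $L_\sigma$ of its link spanned by $V'$ is the nerve of the arrangement induced on $\sigma^\perp\cong\HH^{n-j}$. So it is homotopy equivalent to the codimension-one skeleton of a cell decomposition of $\HH^{n-j}$, and it is $(n-j-2)$-connected. The complex spanned by $V\cup V'$ is built from $L_\emptyset$ by attaching the cones $\sigma*L_\sigma$ along the $(n-3)$-connected complexes $\partial\sigma*L_\sigma$. It is therefore $(n-2)$-connected.
\end{proof}

Theorem \ref{thm:singer} follows from part (a) below by Poincar\'e duality.

\begin{proposition}\label{prop:singer}
Let $G$ be a tame lattice of a form $q$ of signature $(n,1)$, with $2\le n\le12$. Then $h_m(G)=0$ if
\begin{enumerate}
\item[(a)] $2m+2\le n$, or
\item[(b)] $2m+1=n$ and $q$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $n$. We may assume that $m\ge1$, since $G$ is infinite. In case (a) we let $G$ act on $\cK$; if $n$ is even, Lemma \ref{lem:forms} lets us choose $d$ so that the complements of the vertices are admissible. In case (b) we rescale $q$ to $I_{2m,1}\oplus\langle d\rangle$ and let $G$ act on $\cK'$.

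The stabiliser $G_\sigma$ of a $j$-simplex fixes it pointwise, because $G$ has level $4$, and is a tame lattice in dimension $n-1-j$. By Lemma \ref{lem:connected}, the equivariant spectral sequence
\[
E^1_{j,i}=\bigoplus_{[\sigma],\ \dim\sigma=j}D_G\otimes_{D_{G_\sigma}}h_i(G_\sigma)
\]
computes $h_m(G)$ in total degree $m$. By induction, $E^1_{j,m-j}=0$ whenever $2m+3\le n+j$.

In case (a) this leaves only the term with $j=0$ and $n=2m+2$, which vanishes by (b) in dimension $n-1$. In case (b) it leaves $j=0,1$. The term with $j=1$ vanishes by Lemma \ref{lem:forms}: we use (b) in dimension $n-2$ if $m\geq2$, and the fact that $G_\sigma$ is infinite if $m=1$. So $h_m(G)$ is spanned by the images of the groups $h_m(G_v)$ for the vertices $v$. These images are zero by Proposition \ref{prop:dies}.
\end{proof}

\section{Novikov homology}\label{sec:novikov}

From now on $n=2k\in\{8,10,12\}$, the group $G$ is a tame finite-index subgroup of $\Gamma=\Gamma_n$, and $M=\HH^n/G$.

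\subsection{Expansions}
Let $\psi$ be a homomorphism from $G$ to an ordered abelian group. Let $\cN(G,\psi;R)$ be the ring of series with coefficients in $R$ whose support lies in some $Y\langle X\rangle$. Here $X,Y\subset G$ are finite, $\psi$ is positive on $X$, and $\langle X\rangle$ is the monoid generated by $X$. If $R=\Q$, we require the coefficients of each series to lie in some $\Z[1/N]$. By Dickson's lemma, the support meets each level of $\psi$ in a finite set. We note three more properties.

\begin{enumerate}
\item[(N1)] If $\psi$ is positive on the support of $a$, then $1-a$ is invertible. Indeed, by Dickson's lemma each positive word $yx_1\cdots x_l$ has a positive subword of bounded length that begins with $y$. The other letters can be moved to the front, after conjugation by a prefix of this subword. So the support of $a$ lies in a monoid generated by finitely many positive elements.
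\item[(N2)] Splitting a series along the cosets of a finite-index subgroup $G'$ gives a matrix over $\cN(G',\psi;R)$. To see this, decompose a path in the Schreier graph of $G'$ with respect to $X$ into simple cycles and a simple path.
\item[(N3)] The series also belongs to $\cN(G,\psi';R)$ for every $\psi'$ that is positive on $X$.
\end{enumerate}
If $\psi$ is a character, then $\cN(G,\psi;R)$ lies in its Novikov ring. By (N2) and (N3), identities in this ring persist under perturbation.

\begin{definition}
A \emph{tower} is a descending sequence of finite-index normal subgroups $G=G_0\ge G_1\ge\cdots$ with characters $\psi_j\colon G_j\to\R$. We require the kernels $K_j$ to be normal in $G$, to satisfy $K_{j+1}\le K_j\le G_{j+1}$, and to have trivial intersection.
\end{definition}

Since $G$ is RFRS, there are towers with $\psi_0$ arbitrarily close to any given character. The \emph{opposite} tower has characters $-\psi_j$. Given a tower, put $\Psi_j=(\psi_0,\dots,\psi_j)\colon G_j\to\R^{j+1}$, with the lexicographic order, and
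\[
\cN(R)=\bigcup_j \mathrm{Mat}_{[G:G_j]}\big(\cN(G_j,\Psi_j;R)\big).
\]
We view its elements as operators on series on $G$ that commute with right multiplication by some $G_j$. The ring $RG$ embeds by left multiplication.

Let $p$ be a prime, and fix a bi-order $<$ on $G$. The ring $\big(\varprojlim_m(\Z/p^m)((G))\big)[1/p]$ is a division ring with a discrete valuation $v_p$. By (D1) it contains the ring $D_G$ for $\F=\Q$. Let $\cO_p\subset D_G$ be the subring where $v_p\ge0$.

The first part of the next result is a form of the theorem of Kielak \cite{Kie20}; see also \cite{JZ21} and the proof by Okun and Schreve \cite{OS24}, whose use of orders we follow.

\begin{proposition}\label{prop:expand}
Fix a tower. The natural maps on the group rings extend to ring homomorphisms
\begin{enumerate}
\item $D_G\to\cN(\F)$, for every prime field $\F$;
\item $\cO_p\to\cN(\Z/p^m)$, for every prime $p$ and every $m\geq 1$.
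\end{enumerate}
For $H\le G$, the image of an element of $D_H$ sends each $g\in G$ to a series supported in $Hg$.
\end{proposition}

\begin{proof}
We prove (2); for (1) it suffices to ignore the valuation. Let $L_j$ be the $p$-adic division ring above, for the group $G_j$ ordered first by $\Psi_j$ and then by $<$. The ring $D_G$ acts on $V_j=D_G\otimes_{D_{G_j}}L_j$, which is a space of series on $G$. This action has the stated support property.

Order $G/K_j$ by declaring $g$ positive when $\psi_i(g)>0$ for the first $i$ with $g\notin K_i$. This order is invariant under $G$ on the left and under $G_j$ on the right. For $v\in V_j$ non-zero, let $\ord v\in G/K_j$ be the least coset that meets the support of $p^{-v_p(v)}v$ modulo $p$.

We claim that for each non-zero $x\in D_G$ there is an order-preserving bijection $\pi$ of $G/K_j$ such that
\begin{equation}\label{eq:monotone}
v_p(xv)=v_p(x)+v_p(v),\qquad \ord(xv)=\pi(\ord v).
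\end{equation}
If $x\in gD_{K_j}$, this holds with $\pi$ the translation by $g$. Next, suppose that $x$ is a sum of such elements, for distinct cosets $gK_j$. The leading terms lie in distinct cosets and cannot cancel. So \eqref{eq:monotone} holds with $\pi$ the pointwise minimum of the translations given by the summands of least valuation. Finally, \eqref{eq:monotone} passes to products and inverses, so the claim follows from (D2).

Say that $x\in\cO_p$ \emph{expands} if for every $m$ there is an element of $\cN(\Z/p^m)$ that gives the action of $x$ modulo $p^m$ on $V_j$, for all large $j$. The elements $p^{-a}x$ with $x$ expanding form a subring of $D_G$ that contains $\Q G$, and those that lie in $\cO_p$ expand. We must show that this subring is closed under inverses. So let $x$ expand, with $v_p(x)=0$. It suffices to invert its image $\bar x\in\cN(\Z/p)$, since units lift along nilpotent ideals.

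Fix a large $j$. For $g\in G$, the part of $\bar xg$ in its leading $K_j$-coset is a finite sum. There are finitely many such sums, up to right multiplication by $G_j$. Choose $l\geq j$ so that the support of each of them injects into $G/K_l$. Then the leading $K_l$-coset of every $\bar xg$ contains a single term.

By \eqref{eq:monotone} these terms define an invertible monomial matrix $\mu$, and $\bar x=\mu(1-b)$, where $b$ strictly increases $\ord$ on $V_l$. The diagonal entries of $b$ have $\Psi_l$-positive support. By (N1) the first diagonal entry of $1-b$ is invertible, and its Schur complement is again the identity minus an operator that strictly increases $\ord$. By induction on the size of the matrix, $1-b$ is invertible.
\end{proof}

Finitely many elements of $\cN(R)$ involve one group $G_j$ and one finite set $X$. For small $\epsilon>0$ the character $\psi_0+\epsilon\psi_1+\dots+\epsilon^j\psi_j$ is positive on $X$, and so are the nearby rational characters. By (N3), we can thus transfer finitely many identities from $D_G$ to the ring $\cN$ of a rational perturbation $\varphi$ of $\psi_0$. By using also the opposite tower, we can do so for $\varphi$ and $-\varphi$ at once.

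Call a subgroup of $\Gamma$ \emph{thick} if it is infinite, finitely presented, and has vanishing first $\ell^2$-Betti number over $\Q$.

\begin{corollary}\label{cor:thick}
Given finitely many thick subgroups $A\le\Gamma$, every character of $G$ can be perturbed so that the restrictions of $\pm\varphi$ to all the groups $G\cap gAg^{-1}$, with $g\in\Gamma$, lie in $\Sigma^1$.
\end{corollary}

\begin{proof}
These groups $H$ fall into finitely many $G$-conjugacy classes. For each class, the presentation complex has a chain contraction over $D_H$ in degrees at most $1$. We transfer these contractions as above. By the support property we obtain contractions over the Novikov rings of all the groups $G_j\cap gHg^{-1}$ with $g\in G$, and Sikorav's criterion applies.
\end{proof}

\subsection{The homology of kernels}
Chen \cite{Che26} has used geodesic hypersurfaces to prove vanishing results of the following kind for congruence lattices. We need the result for all finite-index subgroups.

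\begin{lemma}\label{lem:kernel}
Let $\F=\Q$. For every non-zero rational character $\varphi$ of $G$ we have $h_i(\ker\varphi)=0$ for $i<k$.
\end{lemma}

\begin{proof}
We may pass to finite-index subgroups. Suppose that $G/K$ is free abelian and $K\le H\le G$. By (D2), we have $h_i(H)=0$ if and only if $h_i(K)$ is a torsion module over $D_K*H/K$.

\emph{Wall classes.} Each mirror of $\Gamma$ projects to an embedded two-sided hypersurface of $M$. We call its dual class $\omega$ a \emph{wall class}. In the dual tree the edge groups have $h_*=0$, as they are odd-dimensional lattices. Since $h_i(G)=0$, the vertex groups have $h_i=0$ by Mayer--Vietoris. The group $\ker\omega$ acts on the tree with the same stabilisers, so $h_i(\ker\omega)=0$.

\emph{Their span.} Let $\omega_1,\dots,\omega_r$ be a maximal independent set of wall classes, with common kernel $K$. Choose $x_1,\dots,x_r\in G/K$ dual to them up to scalars, and let $y\in h_i(K)$. For each $l$, some non-zero polynomial over $D_K$ that does not involve $x_l$ annihilates $y$. Let $\mu_l$ be its leading monomial in the degree-lexicographic order.

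The span of the elements $x^\alpha y$ with $|\alpha|\le\nu$ is spanned by those for which no $\mu_l$ divides $x^\alpha$. Such an $\alpha$ has at least two coordinates below a fixed bound, so this span has dimension $O(\nu^{r-2})$. Now let $\varphi$ be a combination of wall classes. A suitable coset of $\ker\varphi/K$ contains at least a constant times $\nu^{r-1}$ of the monomials $x^\alpha$. These satisfy a linear relation on $y$, and hence $h_i(\ker\varphi)=0$.

\emph{A tower of wall classes.} Let $G_{j+1}$ be the common kernel of the wall classes of $G_j$ modulo $2$, and let $\psi_j$ be a generic real combination of these classes. We check that $\bigcap G_j=1$. By \cite{HW10} we may assume that the cube complex dual to the mirrors embeds, convexly and $G$-equivariantly, in the Davis complex of a finitely generated right-angled Coxeter group $W_0\geq G$. Agol \cite[proof of Theorem 2.2]{Ago08} constructs a chain $W_0>W_1>\cdots$ with trivial intersection, where $W_{j+1}$ is the kernel of the mod $2$ intersection number with a $W_j$-orbit of hyperplanes. By induction $G_j\le W_j$. So we have a tower. Proposition \ref{prop:expand} and Sikorav's criterion now give, on a finite-index subgroup, a rational combination $\varphi'$ of wall classes whose kernel is of type $\mathrm{FP}_{k-1}(\Q)$.

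\emph{The general case.} We may assume that $\varphi$ and $\varphi'$ are independent. Put $K=\ker\varphi\cap\ker\varphi'$. Over the Noetherian ring $D_K*(\ker\varphi'/K)=D_K*\Z$, the module $h_i(K)$ is finitely generated and torsion. So it is finite-dimensional over $D_K$, and hence it is torsion over $D_K*(\ker\varphi/K)$.
\end{proof}

\subsection{Integer coefficients}
The \emph{constant term} of a Novikov series is its part supported on $\ker\varphi$.

\begin{proposition}\label{prop:integral}
Every character of $G$ can be perturbed to a rational character $\varphi$, non-zero on every cusp, such that:
\begin{enumerate}
\item the Novikov homology of $\pm\varphi$ over $\Z$ vanishes in degrees less than $k$;
\item over the integral Novikov ring of $\varphi$ there are a $k$-cycle $y$ and a $k$-cocycle $\eta$ such that $\eta(y)$ has constant term $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
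We work with the cellular chain complex of the universal cover of $M$, as a complex of right modules. For a map $s$ of degree one, defined in degrees less than $k$, write $[s]=\partial s+s\partial$. This is a chain map that sends cycles to boundaries. We call $s$ a \emph{contraction} if $[s]=1$.

\emph{Field coefficients.} The condition on the cusps comes from Corollary \ref{cor:thick}. By Theorem \ref{thm:singer}, for every prime field there is a contraction over $D_G$. Since $\chi(M)\ne0$, there are also a $k$-cycle and a $k$-cocycle over $D_G$ that pair to $1$. We expand these data for $\Q$ along a tower and its opposite. The coefficients lie in some $\Z[1/N]$, and we do the same for the fields $\F_p$ with $p\mid N$. After a perturbation, $\varphi$ is rational and all these data are defined over the rings $\cN(G,\pm\varphi;\F)$.

\emph{Three homotopies.} We describe the argument for $\varphi$. Truncate the contraction over $\Z[1/N]$ and clear denominators. After replacing $N$ with a power, we get $\sigma$ over $\Z G$ with
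\[
[\sigma]=N-u,\qquad\text{where $u$ has $\varphi$-positive support.}
\]

Put $K=\ker\varphi$. By Lemma \ref{lem:kernel} there is a contraction $s$ over $D_K*G/K$, for $\F=\Q$. Choose $a\geq1$ so that $N^as$ has entries in $\cO_p$ for all $p\mid N$. The contractions modulo these primes lift to contractions modulo their powers. By the Chinese remainder theorem there are $\tau$ and $w$ over $\cN(G,\varphi;\Z)$ with
\[
[\tau]=1-N^aw .
\]

Now take a new tower and an integer $j$. We expand $N^as$ modulo $N^j$ by Proposition \ref{prop:expand}(2), and lift the result to $\cN(\Z)$ without enlarging its support. This gives $s'$ with
\[
[s']=N^a+N^jE .
\]
The entries of $s$ involve finitely many cosets of $K$. By the support property, $s'$ and $E$ change $\varphi$ by an amount that is bounded \emph{independently of $j$}. We fix $j$ so large that $u^j$ raises $\varphi$ by more than $E$ and $w$ together can lower it.

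Let $\psi$ be a rational character of a finite-index subgroup such that $s'$ and $E$ are defined over its Novikov ring. For small rational $\epsilon>0$, the maps $\sigma,\tau,s'$ are all defined over the Novikov ring of $\varphi+\epsilon\psi$. Moreover, $\theta=-u^jEw$ raises the corresponding height function by a positive amount. The maps $u,w,E$ commute with $\partial$, because the coefficients are torsion-free. So for every cycle $z$ of degree less than $k$ we have homologies
\[
z\sim N^awz\sim -N^jEwz\sim\theta z .
\]
Since $1-\theta$ is an invertible chain map in these degrees, every cycle is a boundary. We run the same argument for $-\varphi$ with the opposite tower, and choose $\psi$ and $\epsilon$ for both at once. Renaming $\varphi+\epsilon\psi$ as $\varphi$, we obtain (1).

\emph{The pair.} The cusps are acyclic over the Novikov rings. By (1) and Poincar\'e duality, the identity of the integral Novikov complex is homotopic to a chain map $e$ that vanishes outside degree $k$. Take one of the pairs $(y,\eta)$ over a field, and truncate it at a high level to $(y^\circ,\eta^\circ)$. Then $ey^\circ$ is a cycle, $\eta^\circ e$ is a cocycle, and their pairing has constant term $1$ over the field.

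Clearing denominators in the rational case gives an integral pair $(y_1,\eta_1)$ with constant term $N^c$, for some $c$. Lifting the truncations for all $p\mid N$ simultaneously gives an integral pair $(y_2,\eta_2)$ whose constant term is $1$ modulo each such $p$. Take $g\in G$ with $\varphi(g)$ large, and put $y=y_2+Ny_1g^{-1}$. The constant term of $g\eta_1(y)$ is $N^{c+1}$, while that of $\eta_2(y)$ is invertible modulo $N^{c+1}$. So a $\Z[\ker\varphi]$-linear combination of $g\eta_1$ and $\eta_2$ satisfies (2).
\end{proof}

\section{Finitely presented kernels}\label{sec:fp}

The aim of this section is the following result. For $n=8$ it is due to \cite{IMM24}.

\begin{proposition}\label{prop:fp}
Some finite-index subgroup $G\le\Gamma$ has a character $\varphi$ with $\pm\varphi\in\Sigma^2$.
\end{proposition}

\subsection{Null cosets}
Given $G$ and $\varphi$, fix a $\varphi$-equivariant height function $h$ on the Cayley complex of $\Gamma$. An \emph{$R$-loop} is a closed sequence of elements of $\Gamma$, with consecutive ones at distance at most $R$ and joined by geodesics.

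\begin{definition}
A coset $gA\subseteq\Gamma$ is \emph{null} if for every $R$ there is $\lambda$ such that, for all $a$, every $R$-loop in $gA\cap\{h\ge a+\lambda\}$ contracts in $\{h\ge a\}$.
\end{definition}

The contraction may leave $gA$. So every coset in a bounded neighbourhood of a null coset is null. If $\varphi$ restricts to an element of $\Sigma^2$ on $G\cap gAg^{-1}$, then $gA$ is null. This happens, for instance, if $A$ is virtually abelian and the restriction is non-zero. The next lemma is a relative version of a criterion of Meier, Meinert and VanWyk \cite{MMV98}.

\begin{lemma}\label{lem:glue}
Let $A\le\Gamma$ act cocompactly and without inversions on a simply connected simplicial complex $Z$. Suppose that $\varphi$ restricts to an element of $\Sigma^1$ on the intersection of $G$ with every conjugate of every cell stabiliser. If all the cosets of vertex stabilisers contained in $gA$ are null, then $gA$ is null.
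\end{lemma}

\begin{proof}
Fix $R$. Choose a finite connected subcomplex $Z_0$ whose translates cover $Z$, and such that $yZ_0$ meets $y'Z_0$ whenever $y,y'\in A$ are at distance at most $R$. For a simplex $\sigma$, put $Y_\sigma=\{gy:\sigma\subseteq yZ_0\}$. This set is uniformly close to a coset of a cell stabiliser. There are finitely many $G$-orbits of such sets, so all the constants below are uniform.

Fix $a$, and work in the fundamental groupoid of $\{h\ge a\}$. By the $\Sigma^1$ condition, $Y_\sigma$ has arbitrarily high points, and any two sufficiently high points $x,x'$ are joined by a high path in $Y_\sigma$ with bounded steps. If $\sigma$ is a vertex $z$, the class $[x,x']_z$ of this path is unique by nullity. If $x,x'\in Y_{zz'}$ for an edge $zz'$, it follows that $[x,x']_z=[x,x']_{z'}$.

Choose a high base point $x_z\in Y_z$ for every vertex. Label the edge $zz'$ by $[x_z,x]_z[x,x_{z'}]_{z'}$, which does not depend on the high point $x\in Y_{zz'}$. The labels around a triangle $\sigma$ have trivial product, as we see by taking $x\in Y_\sigma$. So the same holds for every loop of $Z$. Finally, let $(gy_i)$ be a high $R$-loop. Its class is conjugate to the product of the labels along a loop of $Z$ that runs successively through the subcomplexes $y_iZ_0$. Hence it is trivial.
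\end{proof}

Such an action exists whenever $A$ is the colimit of a diagram of subgroups indexed by a finite simply connected complex \cite[Chapter II.12]{BH99}. We will use finitely many such diagrams, and all the groups in them will be thick. By Corollary \ref{cor:thick}, the $\Sigma^1$ hypothesis then holds after a perturbation, and we assume it from now on.

Infinite virtually abelian groups and lattices in dimension at least $3$ are thick. So is a finitely presented group generated by two thick subgroups with infinite intersection. For $m\geq5$ the group $\Theta_m$ is generated by $\Theta_{m-1}$ and $\Theta_{m-2}\times B_2$, so $\Theta_m$ is thick for all $m\ge3$. Similarly, $E_9$ is virtually abelian, $E_{10}$ is a lattice in $\HH^9$, and $E_{11}$ is thick.

\subsection{Propagation}
Let $\Delta\le\Gamma$ be generated by the Coxeter generators with roots of norm $2$. Thus $\Delta=E_n$ for $n=8,10$, and $\Delta=\langle E_{12},\rho\rangle$ for $n=12$. No odd label joins them to the remaining generators, so $\Gamma=W\rtimes\Delta$, where $W$ is a right-angled Coxeter group. The generators of $W$ are the reflections in the $\Delta$-translates of the simple roots of norm $1$, and two of them commute exactly when their roots are orthogonal. For a set $T$ of such roots, let $W(T)$ be the subgroup they generate.

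Let $\cE_m$ be the orbit of $e_m$ under $E_m$. For $m=3,4,5$ the group $W(\cE_m)$ has finite index in $\Theta_m$, and is the reflection group of the right-angled polytope $P^m$ of \cite{IMM23,IM25}. The sixteen elements of $\cE_5$ are
\[
e_i,\qquad l_{ij}=e_0-e_i-e_j,\qquad c=2e_0-e_1-\dots-e_5\qquad(1\le i,j\le5,\ i\neq j).
\]

For $\delta\in\Delta$, let $\mathsf N_m(\delta)$ be the statement that $w\delta\Theta_m$ is null for all $w\in W$. It implies $\mathsf N_{m-1}(\delta)$. It is unchanged if we multiply $\delta$ on the right by an element of $E_m$, or by an element that commutes with $\Theta_m$.

\begin{lemma}\label{lem:two}
For $5\le m\le n$, the statements $\mathsf N_{m-1}(\delta)$ and $\mathsf N_{m-1}(\delta s_{m-1})$ together imply $\mathsf N_m(\delta)$.
\end{lemma}

\begin{proof}
We start with $m=5$. Here we call a subgroup $A\le W$ null if all the cosets $w\delta A$ are. By hypothesis $W(\cE_4)$ and $W(s_4\cE_4)$ are null. Put $S=\cE_4\cup s_4\cE_4$, and for $i=1,2,3$ put $Q_i=\{e_j,l_{ij}:1\le j\le 5,\ j\ne i\}$. The group $W(Q_i)\cong D_\infty^4$ is null.

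The orthogonal pairs in $S$ that lie neither in $\cE_4$ nor in $s_4\cE_4$ are
\[
(e_4,e_5),\quad(e_4,l_{i5}),\quad(l_{i4},e_5),\quad(l_{i4},l_{i5})\qquad(i\le3),
\]
and these lie in $Q_i$. So $W(S)$ is the colimit of a diagram over three triangles with a common edge. The $i$-th triangle has vertex groups $W(\cE_4)$, $W(s_4\cE_4)$ and $W(Q_i)$, and its other groups are their intersections. These intersections are $W(\cE_3)$, $D_\infty^3$ and $D_\infty^2$. By Lemma \ref{lem:glue}, the group $W(S)$ is null.

We now add the two missing roots, first $c$ and then $l_{45}$. Each step amalgamates the previous group with $A\times\Z/2$ along one of its subgroups $A$. For $l_{45}$ the group $A$ is a copy of $W(\cE_4)$. For $c$ it is such a copy with one generator removed. This group is also thick, because it is a factor of an amalgam decomposition of $W(\cE_4)$ over the $\ell^2$-acyclic group $W(\cE_3)$. So $W(\cE_5)$ is null.

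Let $m\ge6$, and put $s=s_{m-2}$ and $t=s_{m-1}$. The set of $\delta$ that satisfy the hypothesis is closed under right multiplication by $t$ and by $E_{m-2}$. We show that it is also closed under $s$. If $\delta$ is in this set, then $\mathsf N_{m-1}(\delta s)$ and $\mathsf N_{m-1}(\delta ts)$ hold. Since $t$ commutes with $\Theta_{m-2}$, we get $\mathsf N_{m-2}(\delta st)$ and $\mathsf N_{m-2}(\delta tst)$. As $tst=sts$, induction gives $\mathsf N_{m-1}(\delta st)$, as required. It follows that $\mathsf N_{m-1}$ holds on all of $\delta E_m$. In other words, every coset of $\Theta_{m-1}$ in $w\delta\Theta_m$ is null.

Consider the triangle of groups with vertex groups $\Theta_{m-j}\times B_j$, for $j=1,2,3$. Its edge groups are
\[
\Theta_{m-2}\times B_1\times B_1,\qquad\Theta_{m-3}\times B_2\times B_1,\qquad\Theta_{m-3}\times B_1\times B_2,
\]
and its face group is $\Theta_{m-3}\times B_1^3$. The colimit is generated by the Coxeter generators of $\Theta_m$, any two of which lie in a common vertex group. So the colimit is $\Theta_m$. Each vertex group is virtually contained in $\Theta_{m-1}$, and Lemma \ref{lem:glue} gives $\mathsf N_m(\delta)$.
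\end{proof}

\subsection{The initial character}
For $5\le j\le n$ and $x\in\cE_5$, let $x^j$ be obtained from $x$ by replacing $e_5$ with $e_j$. Let $\cE^j$ be the resulting copy of $\cE_5$, and let $T=\bigcup_j\cE^j$.

\begin{lemma}\label{lem:seed}
Some finite-index subgroup of $W(T)$ has a character $\varphi_T$ such that $\pm\varphi_T$ restrict to elements of $\Sigma^2$ on a finite-index subgroup of every conjugate of every $W(\cE^j)$.
\end{lemma}

\begin{proof}
The set $\cE_5$ consists of $\cE_4$, the root $e_5$, and five roots $x$ with $x\cdot e_5=-1$. Write $r=r_5$, and $r_x$ for the reflection in $x$. Let $\Omega$ be the set of tuples $(g_5,\dots,g_n)$ of elements of $W(\cE_5)$ that lie in a single coset $g\langle r\rangle$. We let the generators of $W(T)$ act on $\Omega$ on the right as follows.
\begin{itemize}
\item A root $y\in\cE_4$ multiplies every entry by $r_y$.
\item The root $e_j$ multiplies $g_j$ by $r$.
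\item The root $x^j$ replaces $g_j$ with $g_jr_x$. For $l\ne j$, it replaces $g_l$ with $g_jr_xr$ if $g_l=g_j$, and with $g_jr_x$ otherwise.
\end{itemize}
The relations that involve $\cE_4$ hold, since $W(\cE_4)$ commutes with $r$. The remaining orthogonal pairs are $(e_j,e_l)$, $(e_j,x^l)$ and $(x^j,x^l)$, with $j\ne l$, and $(x^j,x'^j)$ with $x\ne x'$. For the last kind, note that $x^j$ multiplies $g_j$ by $r_x$ and each $g_j^{-1}g_l\in\langle r\rangle$ by $r$. So it is an involution, and it commutes with $x'^j$.

For the other kinds, identify a coset of $\langle r,r_x\rangle\cong D_\infty$ with $\Z\times\{\pm1\}$, so that $r$ and $r_x$ send $(i,\epsilon)$ to $(i,-\epsilon)$ and $(i+\epsilon,-\epsilon)$. A tuple becomes $(i;\epsilon_5,\dots,\epsilon_n)$. The root $e_j$ changes the sign of $\epsilon_j$, while $x^j$ adds $\epsilon_j$ to $i$ and then changes the sign of $\epsilon_j$. These operations commute for distinct indices.

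So $W(T)$ acts on $\Omega$. This action commutes with the diagonal left action of $W(\cE_5)$, which is free and has finitely many orbits. By \cite{IMM23}, some finite-index subgroup $H\le W(\cE_5)$ is the fundamental group of a manifold that fibres over the circle, so it has a character $\psi$ with $\pm\psi\in\Sigma^2$. Fix $\omega\in\Omega$. If $w\in W(T)$ acts trivially on $H\backslash\Omega$, write $\omega w=u\omega$ with $u\in H$, and put $\varphi_T(w)=\psi(u)$.

The group $W(\cE^j)$ acts on the $j$-th entry by right multiplication. So for $w$ in a finite-index subgroup of $W(\cE^j)\cong W(\cE_5)$ we have $\varphi_T(gwg^{-1})=\psi(g_jwg_j^{-1})$, where $g_j$ is the $j$-th entry of $\omega g$.
\end{proof}

\begin{lemma}\label{lem:place}
There are a finite-index normal subgroup $\Delta'\le\Delta$ and representatives $\delta_i$ of the double cosets $\Delta'\backslash\Delta/E_n$ with the following properties.
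\begin{enumerate}
\item The roots $\delta_ix$, with $x\in T$, lie in distinct $\Delta'$-orbits for distinct pairs $(i,x)$.
\item If $x,y\in\delta_iT$ and $\delta'x\cdot y=0$ for some $\delta'\in\Delta'$, then $x\cdot y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta'$ be a principal congruence subgroup of large level. Then (2) holds, and so does (1) for each fixed $i$, whatever the representatives. If $n=8,10$ there is only one double coset and we are done.

Let $n=12$. The group $E_n$ acts transitively on the infinite set $\cE_n$, so $T$ has $2|T|$ pairwise disjoint translates $\varepsilon_lT$, with $\varepsilon_l\in E_n$. We take the level so large that they remain disjoint modulo $\Delta'$. Choose any representatives $\delta_i$, and call the sets $\delta_i\varepsilon_lT$ the \emph{candidates} for $i$. Join two candidates if they meet a common $\Delta'$-orbit.

The stabiliser of $e_{12}$ in $\Delta$ is the standard subgroup $E_{11}\times\langle\rho\rangle$, which meets $E_{12}$ in a subgroup of index $2$. So a $\Delta'$-orbit meets $\delta_i\cE_n$ for at most two values of $i$, and every candidate has at most $|T|$ neighbours. By Haxell's theorem \cite{Hax01}, a graph of maximum degree at most $|T|$, partitioned into classes of size $2|T|$, has an independent set that meets every class. This set gives the required representatives.
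\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fp}]
By Lemma \ref{lem:place} there are retractions $W\rtimes\Delta'\to W(\delta_iT)\cong W(T)$. The $i$-th one sends the reflection in $\delta'x$ to the reflection in $x$, for $x\in\delta_iT$ and $\delta'\in\Delta'$. It kills $\Delta'$ and all the other generators of $W$, including those of $W(\delta_{i'}T)$ for $i'\ne i$.

Let $\varphi$ be the sum of the pullbacks of $\varphi_T$, restricted to a tame finite-index subgroup $G$. By Lemma \ref{lem:seed}, it restricts to an element of $\Sigma^2$ on every conjugate of every $W(\delta_i\cE^j)$ by an element of $W\rtimes\Delta'$. This survives the perturbation given by Corollary \ref{cor:thick}.

So $\mathsf N_5(\delta\pi)$ holds for all $\delta\in\Delta'\delta_i$ and all permutations $\pi$ of $e_5,\dots,e_n$. By Lemma \ref{lem:two} and induction, $\mathsf N_m(\delta\pi)$ holds for all $m\le n$. Since $\Gamma=\bigcup_iW\Delta'\delta_iE_n$, every coset of $\Theta_n$ is null.

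If $n=8$, then $\Gamma=\Theta_8$. If $n=10$, then $\Gamma=\Theta_{10}*_{E_{10}}(E_{10}\times\langle\rho\rangle)$. If $n=12$, then $\Gamma$ is the colimit of the triangle of standard subgroups that omit one, two or three of $\rho,s_9,s_{11}$. The vertex groups are $\Theta_{12}$, a virtually abelian group, and $E_{11}\times(\Z/2)^2$. The other four groups contain $E_9$ or $E_{11}$ with finite index.

In each case $\Gamma$ is null, by Lemma \ref{lem:glue}. As $\Gamma$ is thick, we may also assume that $\varphi\in\Sigma^1$, and so $\varphi\in\Sigma^2$. The same argument applies to $-\varphi$.
\end{proof}

\section{The Morse function}\label{sec:handles}

We apply Proposition \ref{prop:integral} to the character of Proposition \ref{prop:fp}. After rescaling, we have an epimorphism $\varphi\colon G\to\Z$, with finitely presented kernel $K$, that satisfies the conclusions of Proposition \ref{prop:integral}. We now use the handle exchanges of Browder--Levine and Farrell \cite{BL66,Far71}; compare also \cite{Paj96} for closed manifolds.

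The components of $\partial M$ are flat and $\varphi$ is non-zero on each. So $\varphi$ is represented by a map $M\to S^1$ that fibres the boundary. Let $\tM$ be the infinite cyclic cover, and $t$ the deck transformation that moves upwards. A \emph{cross-section} is a compact connected hypersurface $F\subset\tM$ that agrees with a level set near the boundary, and divides $\tM$ into a lower part $U$ and an upper part $V$. We require $\pi_1F\to K$ to be an isomorphism; by van Kampen's theorem the same then holds for $U$ and $V$. Since $K$ is finitely presented, cross-sections exist, by exchanging $1$- and $2$-handles \cite{Far71}.

All homology groups have coefficients in $R=\Z K$. We write $H^-_*$ and $H^+_*$ when chains are allowed to be infinite towards the lower and the upper end respectively. By Proposition \ref{prop:integral} we have $H_i^\pm(\tM)=0$ for $i<k$.

The constant term of the cocycle $\eta$ is an $R$-valued cocycle that vanishes near one end. Its Poincar\'e dual is a cycle that is infinite towards the other end, and it can be taken absolute since $H^\pm_*(\partial\tM)=0$. We thus have classes $y^\pm\in H_k^\pm(\tM)$ with intersection number $y^-\cdot y^+=1\in R$.

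We will use the following standard fact. If $(V,F)$ is $j$-connected, with $1\le j<k$, then any finitely many classes in $H_{j+1}(V,F)$ are represented by disjoint embedded discs. This follows from the Hurewicz theorem and general position. When $j+1=k$ one also pipes the double points off the boundary \cite[Chapter 4]{Wal70}.

\begin{lemma}\label{lem:section}
There is a cross-section with $H_i^-(U)=H_i^+(V)=0$ for all $i<k$.
\end{lemma}

\begin{proof}
Both groups vanish for $i=0$. Suppose that they vanish for $i<j$, where $1\le j<k$. By the exact sequence of $(\tM,U)$, the pair $(V,F)$ is $j$-connected and $H_{j+1}(V,F)\to H_j^-(U)$ is onto.

A contraction moves chains upwards by a bounded amount. So for large $c$ the map $H_j^-(t^{-c}U)\to H_j^-(U)$ is zero, and $H_j^-(U)\cong H_j(U,t^{-c}U)$. This is the lowest homology group of a compact pair that can be non-zero, so it is finitely generated. Lift generators to classes $x_1,\dots,x_a\in H_{j+1}(V,F)$. Represent them by disjoint discs, and transfer the neighbourhoods of these discs from $V$ to $U$. We get a new cross-section, with parts $U'$ and $V'$, such that $H^-_i(U')=0$ for $i\le j$.

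The homology of $(V,V')$ is $R^a$, concentrated in degree $2k-j-1$. If $j<k-1$, it follows that $H_i^+(V')=H_i^+(V)$ for $i\le j$. If $j=k-1$, the same holds provided that $H_k^+(V)\to H_k(V,V')$ is onto. This map is given by the intersection numbers with the discs.

In that case, before choosing the discs, we take translates $(y_i^-,y_i^+)$ of $(y^-,y^+)$, for $i=1,\dots,a$. We choose them so that $y_i^+$ lies above $F$, above all the $x_l$, and above $y_l^-$ for $l<i$. We replace $x_i$ with $x_i+y_i^-$, which has the same image in $H_j^-(U)$. The intersection matrix of these classes with the $y_l^+$ is unitriangular, so the map is onto.

Exchanging the roles of $U$ and $V$, we kill $H_j^+(V)$ in the same way.
\end{proof}

A \emph{block} is a compact $2k$-dimensional cobordism, with a product structure on its side boundary, that is $(k-1)$-connected relative to each end. By handle trading \cite{Wal71}, a block is built on its lower end with handles of index $k$ and $k+1$ only. By duality, the boundary map from the $(k+1)$-handles to the $k$-handles is split injective.

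\begin{lemma}\label{lem:absorb}
Let $X$ and $Y$ be blocks stacked in either order. Suppose that $Y$ has $a$ handles of index $k+1$, and that $X$ has only $k$-handles, at least $a$ of them. Then $X\cup Y$ can be built with $k$-handles only.
\end{lemma}

\begin{proof}
The boundary map of $X\cup Y$ has two components $(\partial_X,\partial_Y)$, and $\partial_Y$ has a left inverse. By adding combinations of the rows of $\partial_Y$, we can turn $a$ rows of $\partial_X$ into the identity matrix. These operations are realised by handle slides. The Whitney trick then cancels all the $(k+1)$-handles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $F$ as in Lemma \ref{lem:section}, and translate $y^\pm$ so that $y^+$ lies above $F$. After passing to a finite cyclic cover of $M$, we may assume that $tF$ lies above both $F$ and $y^-$. The region $B$ between $F$ and $tF$ is then a block, and the pair $y^\pm$ splits a summand $R$ off $H_k(B,F)$. Suppose that $B$ has $a$ handles of index $k+1$. It has $a+b$ handles of index $k$, where $b=|\chi(M)|>0$.

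The relative homology of a stack of $a$ copies of $B$ has a summand $R^a$. Representing its basis by disjoint discs, we split the stack as $B'\cup B''$, where $B'$ consists of $a$ handles of index $k$. The homology of $B''$ relative to its lower end is projective and concentrated in degree $k$. So $B''$ is a block, by duality.

We now add $e$ copies of $B$ below $B'$, one at a time. By Lemma \ref{lem:absorb} the result has only $k$-handles, and there are $a+eb$ of them. For large $e$, the same lemma lets us add $B''$. So the stack of $a+e$ copies of $B$ has a Morse function with critical points of index $k$ only, which is the projection on the side boundary. Gluing its two ends gives the required function on a finite cyclic cover of $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $F$ be a regular fibre. Each finite cyclic cover of $M^n$ consists of two copies of $F\times[0,1]$ and some $k$-handles, which proves the first claim. The infinite cyclic cover is aspherical, and consists of $F\times[0,1]$ and infinitely many $k$-handles. So its fundamental group is of type $\mathcal F_{k-1}$ and has infinite $k$-th Betti number.
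\end{proof}

\section{Related results and some questions}\label{sec:questions}

Battista and Martelli \cite{BM22} ask whether every finite-volume hyperbolic manifold virtually has a perfect circle-valued Morse function. We do not obtain even one example in every dimension.

\begin{question}
Does Theorem \ref{thm:main} hold for every even $n\geq14$?
\end{question}

The main obstacle is Proposition \ref{prop:dies}. The numerator of $\chi(\Gamma_{12})$ is divisible by $691$, so counting dimensions no longer shows that the middle homology is irreducible. If this homology had no proper non-zero subspace invariant under all the lattices of $I_{2k,1}$, for every $k$, the induction of Section \ref{sec:singer} would continue. The last steps of Section \ref{sec:fp} would also need a replacement, since they use the Coxeter diagram.

\begin{question}
Do some hyperbolic manifolds of dimension $9$ or $11$ fibre over the circle?
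\end{question}

By Proposition \ref{prop:singer}, the lattices of admissible forms in these dimensions, such as $\Gamma_{11}$, are $\ell^2$-acyclic over every field. However, our passage to integer coefficients rests on Lemma \ref{lem:kernel}, which has no analogue in the middle degree of an odd-dimensional manifold.

Finally, all our examples are cusped. We do not know a closed example in any dimension greater than $4$.

\end{document}
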